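\documentclass[oneside,english]{amsart}
\usepackage{geometry}
\usepackage{amsthm,amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\step}[1]{\medskip\noindent{\bf #1.}}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dg}{dg}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\emp}{emp}

\begin{document}

\title[Simulated annealing for the spiked Wigner model]{Simulated annealing is Bayes-optimal\\ for the spiked Wigner model}
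\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The spiked Wigner model asks for the recovery of a hidden vector $x\in\{-1,+1\}^n$ from the matrix $\frac{\lambda}{n}xx^\top$ observed in Gaussian noise. Its posterior distribution is the Gibbs measure of a disordered Curie-Weiss model at inverse temperature $\lambda$. We run single-spin Glauber dynamics from a uniformly random configuration and raise the inverse temperature linearly from $0$ to $\lambda$, in a subexponential number $N\gg n^3$ of updates. For every $\lambda>1$, which is the whole regime where recovery is possible, we prove that the overlap with $x$ follows its equilibrium value throughout the run, and that the output has relative entropy $o(n)$ with respect to the posterior. Averages of independent runs approach the minimum mean-square error. Earlier guarantees for Glauber dynamics were confined to inverse temperatures below $1$, and so did not reach the posterior. The proof needs no bound on a mixing time. It rests on an estimate of the disorder that holds in all $2^n$ configurations at once, and that forces every nearly stationary law to satisfy mean-field equations.
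\end{abstract}

\maketitle

\small
\tableofcontents
\normalsize

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Introduction and main results}

Section~\ref{ss:back} describes the problem and Section~\ref{ss:model} the dynamics. Section~\ref{ss:pair} introduces the two wells that the dynamics should follow. Section~\ref{ss:known} recalls what is known at high temperature, and Section~\ref{ss:main} states our result (Theorem~\ref{thm:main} below). Section~\ref{ss:disc} discusses the method and its limits.

\subsection{Background}
\label{ss:back}

Glauber dynamics is a standard tool for Bayesian inference. Simulations suggest that in simple high-dimensional models it performs as well as the optimal estimator, even though its mixing time is exponential in the dimension; see Decelle, Krzakala, Moore and Zdeborov\'a~\cite{DKMZ}. The basic test case is the \emph{spiked Wigner model}, also called $\mathbb{Z}_2$-synchronization. Here recovery is possible precisely when the signal strength $\lambda$ exceeds $1$, the optimal error is known, and message passing attains it \cite{DAM,MV}. For large $\lambda$ there is also a diffusion-based sampler for the posterior \cite{MW}.

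Less is known about Glauber dynamics. Liu, Mohanty, Raghavendra, Rajaraman and Wu~\cite{LMRRW} proved that, for large $\lambda$ and at high temperature, it finds a positive correlation with the signal. They asked, in the setting of the block model, whether simulated annealing can go on to reach the posterior. Rajaraman and Wu~\cite{RW} asked whether Glauber dynamics attains Bayes-optimal performance in polynomial time, and suggested that in the spiked Wigner model annealed Glauber dynamics attains the equilibrium overlap all the way to the posterior temperature. The present paper proves the latter statement for every $\lambda>1$.

Related results concern Langevin dynamics for the spherical spiked model \cite{GGY}, annealed chains for tensor PCA \cite{DS}, and annealing for spherical spin glasses \cite{HMRW}.

\subsection{Annealed spin-flip dynamics}
\label{ss:model}

Fix $\lambda>1$. Let $x$ be uniform on $\{-1,+1\}^n$. Independently, let $W$ be symmetric with zero diagonal and independent $N(0,1/n)$ entries above the diagonal. We call $(x,W)$ the \emph{disorder}. The observation and the Hamiltonian are
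\begin{equation}
\label{eq:M}
M=W+\tfrac{\lambda}{n}(xx^\top-I),\qquad H(\sigma)=\tfrac12\sigma^\top M\sigma,\qquad \sigma\in\{-1,+1\}^n .
\end{equation}
Put $Z_\beta(S)=2^{-n}\sum_{\sigma\in S}e^{\beta H(\sigma)}$, write $Z_\beta$ for the total mass, and let $\mu_\beta=Z_\beta(\cdot)/Z_\beta$. By Bayes' formula, $\mu_\lambda$ is the \emph{posterior} law of $x$ given $M$. The \emph{overlap} $R(\sigma)=\frac1n x\cdot\sigma$ plays the role of the magnetization.

\emph{Simulated annealing} with $N$ updates is the following Markov chain $\{\xi_t\}_{0\le t\le N}$. The configuration $\xi_0$ is uniform. At step $t$ a uniformly chosen spin is resampled from its conditional law under $\mu_{\beta_t}$ given the other spins, where
\begin{equation}
\beta_t=\lambda t/N .
\end{equation}
The chain uses only $M$ and $\lambda$. Given the disorder, we write $\PP$ for the law of the chain and $\nu_t$ for the law of $\xi_t$.

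\subsection{Equilibrium pair}
\label{ss:pair}

With $\zeta$ a standard normal variable, consider the mean-field equations
\begin{equation}
\label{eq:fp}
r=\E\tanh(\beta\lambda r+\beta\sqrt q\,\zeta),\qquad q=\E\tanh^2(\beta\lambda r+\beta\sqrt q\,\zeta).
\end{equation}

\begin{definition}[{\bf Equilibrium overlap}]
\rm For $0\le\beta\le1/\lambda$ put $r_\beta=q_\beta=0$. For $1/\lambda<\beta\le\lambda$ let $(r_\beta,q_\beta)$ be the unique solution of \eqref{eq:fp} with $r>0$ (see Lemma~\ref{lem:well} below). Define
\begin{equation}
\label{eq:phi}
\begin{aligned}
\varphi_\beta(r)&=\E\log\cosh(\beta\lambda r+\beta\sqrt{q_\beta}\,\zeta)+\tfrac14\beta^2(1-q_\beta)^2-\tfrac12\beta\lambda r^2,\\
F(\beta)&=\varphi_\beta(r_\beta),\qquad \cE(\beta)=\tfrac12\lambda r_\beta^2+\tfrac12\beta(1-q_\beta^2).
\end{aligned}
\end{equation}
\end{definition}

For $\beta>1/\lambda$ the function $-\varphi_\beta$ is a double well with minima at $\pm r_\beta$. The value $r=0$ is then a saddle, which the dynamics has to leave.

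\subsection{Recovery at high temperature}
\label{ss:known}

The closest earlier result is the following. It is quoted for comparison only.

\begin{theorem}[{\bf Overlap at high temperature} \cite{RW}]
\label{thm:RW}
Let $\beta\in(0,1)$, $\beta\neq1/\lambda$. Suppose that, with high probability, the Sherrington-Kirkpatrick measures with interaction $\beta W$ and arbitrary uniform field satisfy a modified log-Sobolev inequality with constant $\Omega(1/n)$. Then Glauber dynamics for $\mu_\beta$, stopped at a uniform time in a window of sufficiently large polynomial length, has $|R|\to r_\beta$ in probability.
\end{theorem}

The hypothesis holds for $\beta<0.295$ by \cite{AKV}. For $\beta>1$, the paper \cite{RW} analyses an auxiliary chain that requires knowledge of $x$, from a warm start and under conditions that are checked numerically.

\subsection{Recovery at the posterior temperature}
\label{ss:main}

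We place the disorders for all $n$ on one probability space, in any manner, and write $\KL$ for relative entropy.

\begin{theorem}[{\bf Annealing follows equilibrium}]
\label{thm:main}
Let $\lambda>1$, $N/n^3\to\infty$ and $\log N=o(n)$. For almost every disorder, as $n\to\infty$:
\begin{itemize}
\item[(a)] $\max_{0\le t\le N}\big||R(\xi_t)|-r_{\beta_t}\big|\to0$ in $\PP$-probability;
\item[(b)] $\max_{0\le t\le N}\KL(\nu_t\mid\mu_{\beta_t})=o(n)$.
\end{itemize}
\end{theorem}

\begin{corollary}[{\bf Bayes-optimality}]
\label{cor:main}
Let $\xi^1,\dots,\xi^k$ be the outputs of $k$ independent runs with the same $M$, and let $\hat X=\frac1k\sum_{l}\xi^l(\xi^l)^\top$. Averaging over the disorder and the runs,
\begin{equation}
\lim_{n\to\infty}n^{-2}\,\E\sum_{i,j}(\hat X_{ij}-x_ix_j)^2=(1+\tfrac1k)(1-r_\lambda^2),
\end{equation}
while the infimum of the same error over all estimators based on $M$ tends to $1-r_\lambda^2$.
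\end{corollary}

\subsection{Discussion and outline}
\label{ss:disc}

\step{1} Theorem~\ref{thm:main} has no mixing hypothesis and needs no warm start. There has been recent progress on the Sherrington-Kirkpatrick dynamics throughout $\beta<1$ \cite{OAI}. Such results do not reach the posterior, because at $\beta=\lambda>1$ the noise alone is in its spin glass phase.

\step{2} Our view of the overlap as a magnetization follows the work of den Hollander and Jovanovski~\cite{dHJ} on the Curie-Weiss model with Erd\H{o}s-R\'enyi disorder. They show that in \emph{every} configuration all but a few spins feel the mean field, since the opposite event is rare enough to survive a union bound over the configurations. This lets them follow the magnetization in a mean-field double well, although it is not Markov. In \eqref{eq:M} the disorder changes every local field by order $1$, so the fields do not concentrate. A similar statement holds one derivative higher: in every configuration, all but a few spins have the mean-field \emph{response} to a flip (Lemmas~\ref{lem:unif} and~\ref{lem:fields}).

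\step{3} Other ingredients come from earlier work as well. The use of nearly stationary laws is from \cite{LMRRW}, and the work identity is that of Jarzynski~\cite{J} and Neal~\cite{N}. The recursion \eqref{eq:amp} is Bolthausen's~\cite{B}, here started from the current configuration. The Stein operator in Lemma~\ref{lem:rep} was used by Chatterjee~\cite{C} for the Gibbs measure. The first moment in Lemma~\ref{lem:gauss} follows Bray and Moore~\cite{BM} and Fan, Mei and Montanari~\cite{FMM}. Lemma~\ref{lem:stein} adapts Talagrand's transport argument~\cite{T}, and Lemma~\ref{lem:boch} is a discrete Bochner identity in the spirit of \cite{BCDP}.

\step{4} Theorem~\ref{thm:main}(b) is weaker than closeness in total variation, and we do not expect $n^3$ to be optimal. We also do not treat the dynamics run at $\beta=\lambda$ from the start.

\medskip\noindent{\bf Outline.}
Section~\ref{s:prep} treats the double well and the free energy balance. Section~\ref{s:basic} contains the estimates that are uniform in the configuration. Section~\ref{s:loc} derives mean-field equations for nearly stationary laws, and Section~\ref{s:iso} shows that the relevant solutions are isolated. Section~\ref{s:esc} proves that the dynamics leaves the saddle. Section~\ref{s:proof} completes the proofs. Appendix~\ref{app} computes a determinant.

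%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Preparations}
\label{s:prep}

Section~\ref{ss:well} solves \eqref{eq:fp} and bounds the partition sum. Section~\ref{ss:work} shows that $\nu_t$ is nearly stationary at most times.

For vectors, $|u|$ is the Euclidean norm, $\langle u,v\rangle=\frac1nu\cdot v$ and $\|u\|=|u|/\sqrt n$. Functions and products of vectors are taken coordinatewise. For matrices, $|A|_F$ is the Frobenius norm, $\tr A=\frac1n\sum_iA_{ii}$, and $\dg(A)$ is the vector of diagonal entries. We write $\emp(h)=\frac1n\sum_i\delta_{x_ih_i}$. With $\sigma^j$ the configuration flipped at $j$, put
\begin{equation}
\partial_jf(\sigma)=\tfrac12\sigma_j[f(\sigma)-f(\sigma^j)],\qquad\text{so that}\qquad \partial_j(fg)=f\,\partial_jg+(\partial_jf)\,g(\sigma^j).
\end{equation}
For vector-valued $u$, let $(\nabla u)_{ij}=\partial_ju_i$.

We fix a disorder for which $\|W\|_\op\le3$ for large $n$, and for which the countably many almost sure statements below hold. Constants $C,c>0$ may depend on $\lambda$ and on fixed indices and functions, but not on $n$, $\sigma$ or $\beta\in[0,\lambda]$. Sequences may be indexed by a subsequence of the integers.

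\subsection{Double-well structure}
\label{ss:well}

\begin{lemma}[{\bf Solutions of the mean-field equations}]
\label{lem:well}
Let $0<\beta\le\lambda$.
\begin{itemize}
\item[(a)] The system \eqref{eq:fp} has no solution with $r>0$ if $\beta\le1/\lambda$, and exactly one otherwise. If $\beta<1$, then $r=0$ forces $q=0$.
\item[(b)] The pair $(r_\beta,q_\beta)$ is continuous in $\beta$, and $\beta^2(1-q_\beta)<1$.
\item[(c)] The maximizers of $\varphi_\beta$ are $\pm r_\beta$. Moreover, $\cE(\beta)\ge\beta/2$ and $F(\beta)=\int_0^\beta\cE$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $y=\tanh(a+\sqrt s\,\zeta)$, $u(a,s)=\E y$ and $w(a,s)=\E y^2$. In the variables $a=\beta\lambda r$, $s=\beta^2q$, the system reads $a=\beta\lambda u$, $s=\beta^2w$. With $b=\E[y(1-y^2)]$,
\[
u_a=1-w,\qquad u_s=-b,\qquad w_a=2b,\qquad w_s=\E[(1-y^2)(1-3y^2)]\le1-w .
\]
For $a>0$ we have $b>0$, so $u$ is strictly concave in $a>0$. Hence $a=\beta\lambda u$ has a positive solution $a(s)$ if and only if $\beta\lambda(1-w(0,s))>1$. This solution is unique and satisfies $\beta^2(1-w)\le\beta\lambda(1-w)<1$.

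Let $\beta>1/\lambda$. Then $a(s)$ is defined on an interval $[0,s_0)$, on which it decreases to $0$. The function $G(s)=s-\beta^2w(a(s),s)$ has $G(0)<0$ and $G'=1-\beta^2w_s-2\beta^2b\,a'>0$. By the Gaussian Poincar\'e inequality,
\[
w(0,s_0)\le s_0\,\E\sech^4(\sqrt{s_0}\,\zeta)<s_0(1-w(0,s_0))=s_0/(\beta\lambda),
\]
so $G(s_0-)>0$. Thus $G$ has exactly one zero, which is smooth in $\beta$. It tends to $0$ as $\beta\downarrow1/\lambda$, because $s_0$ does. Since $r^2\le q$ and $w(0,s)\le s$, we obtain (a) and (b).

Concavity of $u$ identifies the maximizers of $\varphi_\beta$. The formula for $F$ is stationary in $(r_\beta,q_\beta)$, so differentiation in $\beta$ and Gaussian integration by parts give $F'=\cE$. Finally, let $\beta>1/\lambda$, $h\sim N(a,s)$ and $\theta=a/s=\lambda r_\beta/(\beta q_\beta)$. Conditioning on $|h|$ gives $r_\beta=\E[\tanh h\tanh\theta h]$. If $\theta<1$, then this exceeds $\theta q_\beta\ge r_\beta$, which is absurd. Hence $\theta\ge1$, so $r_\beta\ge q_\beta$ and $\cE(\beta)\ge\beta/2$.
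\end{proof}

\begin{lemma}[{\bf Upper bound on the partition sum}]
\label{lem:upper}
Almost surely, uniformly in $\beta\in[0,\lambda]$ and $S\subset[-1,1]$,
\[
\tfrac1n\log Z_\beta(R\in S)\le\sup_S\varphi_\beta+o(1).
\]
In particular, $\log Z_\beta\le nF(\beta)+o(n)$.
\end{lemma}

\begin{proof}
Guerra's bound \cite{G} states that, for all $b\in\R$ and $q\in[0,1]$,
\[
\tfrac1n\E\log\Big(2^{-n}\sum_\sigma e^{\frac\beta2\sigma^\top W\sigma+b\,x\cdot\sigma}\Big)\le\E\log\cosh(b+\beta\sqrt q\,\zeta)+\tfrac14\beta^2(1-q)^2 .
\]
By Gaussian concentration and Lipschitz continuity in $(\beta,b)$, the first expectation can almost surely be dropped at a cost $o(1)$, uniformly on compact sets. If $R(\sigma)=r$, then
\[
\beta H(\sigma)\le\tfrac\beta2\sigma^\top W\sigma+\beta\lambda r\,x\cdot\sigma-\tfrac12n\beta\lambda r^2 .
\]
Take $b=\beta\lambda r$ and $q=q_\beta$, and sum over the at most $n+1$ values of $r$.
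\end{proof}

\subsection{Work and dissipation}
\label{ss:work}

Let $\Pi_j$ be the kernel that resamples spin $j$ under $\mu_\beta$, and put
\begin{equation}
\delta=\sigma-\tanh(\beta M\sigma),\qquad d=\sech^2(\beta M\sigma).
\end{equation}

\begin{definition}[{\bf Local equilibrium}]
\rm A map $u\colon\{-1,+1\}^n\to\R^n$ is \emph{admissible} if $\partial_ju_j=0$ for all $j$. The \emph{defect} of a probability measure $\nu$ is
\[
\Theta_\beta(\nu)=\sup\big\{|\E_\nu[\delta\cdot u]|\colon u\text{ admissible},\ \max\nolimits_\sigma|u(\sigma)|\le1\big\}.
\]
A sequence of pairs $(\beta,\nu)$ is a \emph{local equilibrium} if $\Theta_\beta(\nu)=o(\sqrt n)$.
\end{definition}

For any $w$ we have $w_j=\Pi_jw_j+\delta_j\partial_jw_j$, and also $\delta_j^2=d_j-2(\Pi_j\sigma_j)\delta_j$. This yields the integration by parts formula
\begin{equation}
\label{eq:ibp}
\Big|\E_\nu[\delta\cdot w]-\E_\nu\sum_jd_j\partial_jw_j\Big|\le3\,\Theta_\beta(\nu)\,\max_\sigma\Big(\sum_j\big[w_j(\sigma)^2+w_j(\sigma^j)^2\big]\Big)^{1/2}.
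\end{equation}
Define the \emph{work} by $\cW_t=\frac{\lambda}{N}\sum_{0\le s<t}H(\xi_s)$.

\begin{lemma}[{\bf Free energy balance}]
\label{lem:work}
$\mbox{}$
\begin{itemize}
\item[(a)] $\PP[\xi_t\in S,\ \cW_t\ge w]\le e^{-w}Z_{\beta_t}(S)$ for all $t$, $S$ and $w$.
\item[(b)] $\KL(\nu_t\mid\mu_{\beta_t})\le\log Z_{\beta_t}-\E\cW_t$.
\item[(c)] There is a set $\cT$ of $[1-o(1)]N$ times with $\max_{t\in\cT}\Theta_{\beta_t}(\nu_t)=o(n^{-1/2})$.
\end{itemize}
\end{lemma}

\begin{proof}
Since step $t$ preserves $\mu_{\beta_t}$, induction gives $\E[e^{\cW_t}1_{\{\xi_t=\sigma\}}]=2^{-n}e^{\beta_tH(\sigma)}$. This proves (a).

We have $\KL(\nu\Pi_j\mid\mu_\beta)=\KL(\nu\mid\mu_\beta)-\KL(\nu\mid\nu\Pi_j)$. The inequalities of Pinsker and Cauchy-Schwarz give $\Theta_\beta(\nu)^2\le2\sum_j\KL(\nu\mid\nu\Pi_j)$. By convexity, an update therefore lowers the relative entropy by at least $\Theta_\beta(\nu)^2/(2n)$. Summing over the steps, and including the changes of $\beta$, we get
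\[
\KL(\nu_t\mid\mu_{\beta_t})+\frac1{2n}\sum_{s=1}^t\Theta_{\beta_s}(\nu_{s-1})^2\le\log Z_{\beta_t}-\E\cW_t\le Cn .
\]
This proves (b), and shows that the average squared defect is $O(n^2/N)=o(1/n)$. Replacing $\beta_s$ by $\beta_{s-1}$ changes the defect by $O(\sqrt n/N)$, so (c) follows from Markov's inequality.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Basic facts}
\label{s:basic}

Section~\ref{ss:unif} gives the uniform concentration bound. Section~\ref{ss:fields} applies it to the response of a sequence of effective fields.

\subsection{Concentration bounds for the disorder}
\label{ss:unif}

A \emph{word of degree $k$} is a product $A=D_0WD_1\cdots WD_k$ with bounded diagonal matrices $D_l$. A non-crossing pairing of its letters $W$ is evaluated by repeatedly replacing an adjacent paired block $WDW$ by the scalar $\tr D$. Let $\mathsf E(A)$ be the sum of these values over all non-crossing pairings. It is a diagonal matrix, and $\mathsf E$ extends linearly to sums of words. Call $A$ \emph{flat} if $\sum_{i,j}A_{ij}^4=o(n)$. The next lemma is a uniform version of Voiculescu's asymptotic freeness~\cite{V}.

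\begin{lemma}[{\bf Uniform concentration}]
\label{lem:unif}
Almost surely, for each $k$, the matrix $A-\mathsf E(A)$ is flat, uniformly over all words $A$ of degree $k$ with $\|D_l\|_\op\le1$.
\end{lemma}

\begin{proof}
First fix the $D_l$. By Wick's formula, $\E A_{ij}=0$ for $i\ne j$ and $\E A_{ii}=\mathsf E(A)_{ii}+O(1/n)$. The Gaussian Poincar\'e inequality in $L^4$ gives $\E(A_{ij}-\E A_{ij})^4=O(n^{-2})$. Hence
\[
Y=\Big(\frac1n\sum_{i,j}(A-\mathsf E(A))_{ij}^4\Big)^{1/4}
\]
tends to $0$ in probability, uniformly in the $D_l$. On $\{\|W\|_\op\le3\}$ the function $Y$ is $Cn^{-1/4}$-Lipschitz for $|\cdot|_F$. Gaussian concentration for a Lipschitz extension shows that $\{Y>\epsilon,\ \|W\|_\op\le3\}$ has probability at most $e^{-c\epsilon^2n^{3/2}}$ for large $n$. Take a union bound over an $\epsilon$-net of $(C/\epsilon)^{(k+1)n}$ choices of the $D_l$ in the operator norm. Passing to the net changes $Y$ by at most $C\epsilon$.
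\end{proof}

In particular, the $D_l$ may depend on $\sigma$ and on the disorder. Given $D_1,D_2,\dots$, put $D_0=I$ and
\begin{equation}
\label{eq:P}
P_0=I,\qquad P_1=W,\qquad P_{k+1}=WD_kP_k-(\tr D_k)D_{k-1}P_{k-1}.
\end{equation}

\begin{lemma}[{\bf Orthogonality}]
\label{lem:orth}
Let $k\ge1$ and let $A$ be a word of degree less than $k$. Uniformly in all diagonal matrices involved, $P_k$ is flat and
\[
\|\dg(P_kA)\|=o(1),\qquad \big\|\dg(P_kAW)-\tr(D_{k-1}P_{k-1}A)\one\big\|=o(1).
\]
\end{lemma}

\begin{proof}
For any words $A',A''$, the matrix $\mathsf E(A'P_kA'')$ is the sum over those non-crossing pairings of $A'(WD_{k-1}W\cdots D_1W)A''$ that pair no two of the $k$ letters in parentheses. This follows by induction. Indeed, the new first letter can be paired within the parentheses only with its neighbour, and the last term of \eqref{eq:P} removes exactly these pairings.

Hence $\mathsf E(P_k)=\mathsf E(P_kA)=0$. In $P_kAW$ only the fully nested pairing can survive, so $\mathsf E(P_kAW)=\tr\mathsf E(D_{k-1}P_{k-1}A)\,I$. Now apply Lemma~\ref{lem:unif}.
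\end{proof}

\subsection{Response of the effective fields}
\label{ss:fields}

Call a vector-valued function $u$ of $\sigma$ \emph{regular} if
\begin{equation}
\sum_j\big(\partial_j(z\cdot u)\big)^2+\sum_{i,j}\big(\partial_i\partial_j(z\cdot u)\big)^2\le C|z|^2\qquad\text{for all }\sigma\text{ and all }z\in\R^n .
\end{equation}
Then $\|\nabla u\|_\op\le C$. Constant vectors and $\sigma$ itself are regular. Regularity is preserved by sums, and by $\sigma$-independent matrices of bounded operator norm, such as $M$ and $\frac1n\one\one^\top$.

\begin{lemma}[{\bf Chain rule}]
\label{lem:chain}
Let $u^1,\dots,u^p$ be regular, and let $f$ have bounded derivatives of orders $1$, $2$ and $3$. Then $f(u^1,\dots,u^p)$ is regular. Its Jacobian is $\sum_l\diag(\partial f/\partial u^l)\nabla u^l+E$, with $|E_{aj}|\le C\sum_l(\partial_ju^l_a)^2$.
\end{lemma}

\begin{proof}
We write out $p=1$; larger $p$ only adds indices. Put $\alpha_{aj}=|\partial_ju_a|$ and $\gamma_{aij}=|\partial_i\partial_ju_a|$. By regularity, the sums $\sum_a\alpha_{aj}^2$, $\sum_j\alpha_{aj}^2$, $\sum_a\gamma_{aij}^2$ and $\sum_{i,j}\gamma_{aij}^2$ are bounded. Taylor expansion gives, for $i\ne j$,
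\begin{align*}
\partial_jf(u_a)&=f'(u_a)\partial_ju_a+O(\alpha_{aj}^2),\\
\partial_i\partial_jf(u_a)&=f'(u_a)\partial_i\partial_ju_a+f''(u_a)\partial_iu_a\partial_ju_a+O\big((\gamma_{aij}+\alpha_{ai}\alpha_{aj})(\gamma_{aij}+\alpha_{ai}+\alpha_{aj})\big).
\end{align*}
Multiply by $z_a$ and sum over $a$. The terms with $f'$ are controlled by the regularity of $u$. The term with $f''$ is the matrix $(\nabla u)^\top\diag(zf''(u))\nabla u$, of Frobenius norm at most $C|z|$. Each remainder is a product of a factor that is square-summable over the derivative indices and a factor that is square-summable over $a$. Cauchy-Schwarz in $a$ finishes the proof.
\end{proof}

Starting from $m^0=\sigma$, define
\begin{equation}
\label{eq:amp}
q_k=\|m^k\|^2,\qquad h^{k+1}=\beta Mm^k-\beta^2(1-q_k)m^{k-1},\qquad m^{k+1}=\tanh h^{k+1}.
\end{equation}
Since $q_0=1$, no $m^{-1}$ is needed, and $\delta=m^0-m^1$. Note that $\|h^k\|\le C$ uniformly in $k$. From now on $P_k$ is given by \eqref{eq:P} with $D_k=\diag(\sech^2h^k)$, so that $\tr D_k=1-q_k$ for $k\ge1$.

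A \emph{local vector} has coordinates $f(x_i,h^1_i,\dots,h^K_i,q_1,\dots,q_K)$, where $f$ is smooth and bounded with bounded derivatives. We write $A\cong A'$ if both matrices have bounded operator norm and $|A-A'|_F^2=o(n)$ uniformly in $\sigma$ and $\beta$. This relation preserves flatness, and $M\cong W$.

\begin{lemma}[{\bf Response in every configuration}]
\label{lem:fields}
The fields $h^k$ are regular, and $\nabla h^k\cong\beta^kP_k$. Every local vector $f$ is regular, $\nabla f$ is flat, and
\begin{equation}
\label{eq:resp}
\nabla f\cong\sum_k\beta^k\diag(\partial f/\partial h^k)P_k .
\end{equation}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:chain} and induction, $h^k$, $m^k$, $q_k\one$ and all local vectors are regular. In particular, $\sum_j(\partial_jq_k)^2\le C/n$, so $\nabla(q_k\one)\cong0$. We have $\nabla h^1=\beta M\cong\beta P_1$. Suppose that $\nabla h^l\cong\beta^lP_l$ for $l\le k$. These matrices are flat, so the error in Lemma~\ref{lem:chain} satisfies $|E|_F^2=o(n)$. This gives \eqref{eq:resp} for local vectors that involve only these fields, and in particular $\nabla m^l\cong\beta^lD_lP_l$. Comparison of \eqref{eq:amp} with \eqref{eq:P} gives $\nabla h^{k+1}\cong\beta^{k+1}P_{k+1}$.
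\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Mean-field equations for local equilibria}
\label{s:loc}

In Section~\ref{ss:div} we write the increments of \eqref{eq:amp} as divergences. In Section~\ref{ss:tap} we deduce that the recursion converges under any local equilibrium.

\subsection{Divergences}
\label{ss:div}

Let $\mathcal A$ be the class of finite sums of products of $M$ and of matrices $\diag(f)$ with $f$ local. The \emph{degree} counts the factors $M$. For $V\in\mathcal A$ put
\begin{equation}
\bar V_{ij}(\sigma)=\tfrac12[V_{ij}(\sigma)+V_{ij}(\sigma^j)],\qquad \cS V=\bar V\delta,\qquad B=\diag(\delta\sigma).
\end{equation}
Clearly $\cS I=\delta$ and $\cS(MV)=M\,\cS V$.

\begin{lemma}[{\bf Rules for the divergence}]
\label{lem:div}
Let $V\in\mathcal A$ and let $f$ be local.
\begin{itemize}
\item[(a)] For $z\in\R^n$, the vector $u=\bar V^\top z$ is admissible and $|u|^2+|\nabla u|_F^2\le C|z|^2$.
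\item[(b)] $\|\cS(\diag(f)V)-f\,\cS V+\dg(\nabla f\,B\,V^\top)\|=o(1)$, uniformly in $\sigma$.
\item[(c)] Under a local equilibrium, $\langle\one,\cS V\rangle\to0$ in probability.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Fix $\sigma$, and for scalar $g$ let $|g|_*^2=g^2+\sum_j(\partial_jg)^2+\sum_{i,j}(\partial_i\partial_jg)^2$. This is a Hilbert seminorm, and the Leibniz rule gives $|gg'|_*\le C|g|_*|g'|_*$. The coordinates of a local vector have $|f_a|_*\le C$. Applying the factors of $V^\top$ one at a time, we find that $v=V^\top z$ satisfies $\sum_a|v_a|_*^2\le C|z|^2$. Now use $u_j=v_j-\sigma_j\partial_jv_j$.

(b) The definition gives the identity
\[
\cS(\diag(f)V)_i=f_i(\cS V)_i-\sum_j\delta_j\sigma_j\,\partial_jf_i\,V_{ij}(\sigma^j).
\]
The rows of $\nabla f$ have bounded norm, so it suffices to show that $\sum_{i,j}[V_{ij}(\sigma^j)-V_{ij}(\sigma)]^2=o(n)$. Replace the diagonal factors of $V$ one at a time, from left to right. A factor $\diag(f')$, followed by a product $A$ evaluated at $\sigma$, contributes at most $C\sum_{a,j}(\partial_jf'_a)^2A_{aj}^2$. This is $o(n)$ by Cauchy-Schwarz, because $\nabla f'$ is flat and $\sum_{a,j}A_{aj}^4\le Cn$.

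(c) Let $u=\bar V^\top\one$ and $X=\delta\cdot u$. By (a), $|X|\le Cn$ and $\sum_j(\partial_jX)^2\le Cn^2$. Formula \eqref{eq:ibp} with $w=Xu$ gives $\E_\nu X^2\le Cn^{3/2}(1+\Theta_\beta(\nu))=o(n^2)$.
\end{proof}

Put $g^k=m^{k-1}-m^k$ and $v_k=\beta^2(q_{k-1}-q_k)$. We write $u\approx u'$ if $\|u-u'\|\to0$ in probability, and similarly for scalars.

\begin{lemma}[{\bf Increments are divergences}]
\label{lem:rep}
For every $k\ge1$ there is a matrix $V_k\in\mathcal A$ of degree less than $k$, which is a function of $(\sigma,M,\beta)$ only, such that the following hold under every local equilibrium.
\begin{itemize}
\item[(a)] $\cS V_k\approx g^k$.
\item[(b)] $\langle g^k,f\rangle\approx0$ for every local $f$ that involves no field $h^l$ with $l<k$.
\item[(c)] $\langle\one,T_kf\rangle\approx0$ for every local $f$ that involves only the fields $h^k$ and $h^{k+1}$, where
\[
T_kf=(h^k-h^{k+1}-v_k\tanh h^k)f-v_k\,\partial f/\partial h^k .
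\]
\end{itemize}
\end{lemma}

\begin{proof}
Put $V_0=0$, $g^0=0$ and $V_1=I$. Assuming (a) up to $k$, we prove (b) and (c) for $k$, and then (a) for $k+1$.

\step{1} Let $f$ be as in (b). By \eqref{eq:resp} and Lemma~\ref{lem:orth}, the last term in Lemma~\ref{lem:div}(b) is negligible for $V=V_l$ with $l\le k$. Hence
\begin{equation}
\label{eq:pull}
\cS(\diag(f)V_l)\approx fg^l,\qquad l\le k,
\end{equation}
and Lemma~\ref{lem:div}(c) gives (b). In particular, $\langle g^k,m^k\rangle\approx0$. Moreover,
\begin{equation}
\label{eq:trace}
\beta^{k-1}\tr(D_{k-1}P_{k-1}BV_k^\top)\approx\langle m^{k-1},g^k\rangle\approx q_{k-1}-q_k .
\end{equation}
For $k=1$ the first relation is an identity. For $k\ge2$ it follows from Lemma~\ref{lem:div}(b,c) with $f=m^{k-1}$.

\step{2} Let $f$ be as in (c), and apply Lemma~\ref{lem:div}(b) with $V=\beta MV_k$. By Lemma~\ref{lem:orth}, the term $P_{k+1}$ of $\nabla f$ does not contribute, and the term $P_k$ contributes the trace \eqref{eq:trace}. Thus
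\[
\cS(\diag(f)\beta MV_k)\approx f\,\beta Mg^k-v_k\,\partial f/\partial h^k .
\]
By \eqref{eq:amp},
\[
\beta Mg^k=h^k-h^{k+1}-v_km^k+\beta^2(1-q_{k-1})g^{k-1}-v_kg^k .
\]
Removing the last two terms with \eqref{eq:pull}, we obtain
\begin{equation}
\label{eq:next}
\cS\Big(\diag(f)\big[\beta MV_k-\beta^2(1-q_{k-1})V_{k-1}+v_kV_k\big]\Big)\approx T_kf .
\end{equation}
Lemma~\ref{lem:div}(c) gives (c).

\step{3} Let $G_v(z)=\int_0^1\cosh(bz)\,e^{v(1-b^2)/2}\,db$. Differentiating $\sinh(bz)e^{v(1-b^2)/2}$ in $b$ shows that $zG_v-vG_v'=\sinh z$. The vector
\[
f=\frac{G_{v_k}(h^k-h^{k+1})}{\cosh h^k\cosh h^{k+1}}
\]
is local, and
\[
T_kf=\frac{\sinh(h^k-h^{k+1})}{\cosh h^k\cosh h^{k+1}}=g^{k+1}.
\]
Take for $V_{k+1}$ the matrix in \eqref{eq:next} with this $f$.
\end{proof}

\subsection{Limit laws}
\label{ss:tap}

The equations of Thouless, Anderson and Palmer~\cite{TAP} read $\Phi_\beta(h)=0$, where
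\begin{equation}
\Phi_\beta(h)=h+\beta^2(1-\|m\|^2)m-\beta Mm,\qquad m=\tanh h .
\end{equation}

\begin{definition}[{\bf TAP laws}]
\rm A probability measure $\rho$ on $\R$ is a \emph{TAP law at $\beta$} if, along some subsequence, there are $h\in\R^n$ with $\|\Phi_\beta(h)\|\to0$ and $\emp(h)\to\rho$ weakly. We put $r(\rho)=\int\tanh d\rho$ and $q(\rho)=\int\tanh^2d\rho$.
\end{definition}

TAP laws have uniformly bounded second moments. Let $p_v$ be the semigroup of the diffusion $dX_v=\tanh X_v\,dv+dB_v$, with $B_v$ a Brownian motion. Its kernel is
\begin{equation}
\label{eq:kernel}
p_v(h',dh)=e^{-v/2}\,\frac{\cosh h}{\cosh h'}\,N(h',v)(dh).
\end{equation}
Put $\Lambda_\beta(\rho)=\rho\,p_{\beta^2(1-q(\rho))}$.

\begin{lemma}[{\bf Local equilibria are mixtures of TAP laws}]
\label{lem:limit}
Consider a local equilibrium whose inverse temperatures tend to $\beta>0$. Along a subsequence there is a random TAP law $\rho$ at $\beta$ such that, jointly in distribution,
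\[
\emp(h^1)\to\Lambda_\beta(\rho),\qquad R\to r(\rho),\qquad \frac{2\beta H}{n}\to\int h\tanh h\,d\rho+\beta^2(1-q(\rho)),
\]
and $q_k\to\bar q_k$ for all $k$, where $\bar q_k\downarrow q(\rho)$.
\end{lemma}

\begin{proof}
The empirical laws of $(x_i\sigma_i,x_ih^1_i,x_ih^2_i,\dots)$ lie in a compact set. By Skorokhod's representation, along a subsequence we may assume that they converge almost surely, and that countably many chosen instances of Lemma~\ref{lem:rep}(b,c) hold almost surely. Fix such a realization, and let $\rho_k=\lim\emp(h^k)$.

Part (b) gives $\|m^k-m^l\|^2\to\bar q_k-\bar q_l$ for $k<l$. So $\bar q_k$ decreases, and by \eqref{eq:amp} we have $\limsup_n\|h^k-h^l\|\to0$ as $k,l\to\infty$. Hence $\rho_k$ converges to some $\rho$. Since
\[
\Phi_\beta(h^k)=h^k-h^{k+1}-\beta^2(1-q_k)g^k+o(1),
\]
a diagonal argument shows that $\rho$ is a TAP law. Part (b) with $f=x$ gives $R\to r(\rho)$.

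Let $(h,h')$ have the limit law of $(x_ih^k_i,x_ih^{k+1}_i)$, and let $v=\beta^2(\bar q_{k-1}-\bar q_k)\ge0$. Part (c), applied to $xf(xh^k,xh^{k+1})$, gives
\[
\E[(h-h'-v\tanh h)f-v\,\partial f/\partial h]=0\qquad\text{for all }f\in C_c^\infty(\R^2).
\]
This first-order differential equation says that the law of $h$ given $h'$ is $p_v(h',\cdot)$. Thus $\rho_k=\rho_{k+1}p_v$, and composition gives $\rho_1=\Lambda_\beta(\rho)$.

Finally, $2\beta H/n=\langle\sigma,h^1\rangle+o(1)$. By (b) and truncation of $h^1$, this tends to $\int h\tanh h\,d\rho_1$. By \eqref{eq:kernel}, $\int h\tanh h\,p_v(h',dh)=h'\tanh h'+v$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Isolation of the equilibrium pair}
\label{s:iso}

Section~\ref{ss:gauss} shows that stable TAP laws are Gaussian. Section~\ref{ss:barrier} turns this into a free energy barrier around the two wells.

\subsection{Stable TAP laws}
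\label{ss:gauss}

Let $\rho$ have finite second moment, and abbreviate $r=r(\rho)$ and $q=q(\rho)$. Suppose that $q>0$. Let $Q$ be non-decreasing with $Q(\zeta)\sim\rho$, let $\Psi=\tanh-\frac13\tanh^3$, and put $\gamma_\rho=N(\beta\lambda r,\beta^2q)$. Define
\begin{equation}
\begin{aligned}
\mathfrak a(\beta,\rho)&=\max\Big\{\beta^2\int\sech^4d\rho,\ \frac{\beta}{\sqrt q}\,\E[\zeta\,\Psi(Q(\zeta))]\Big\},\\
J(\beta,\rho)&=\frac1{\beta q}\int(h-\beta\lambda r)\tanh h\,d\rho-\beta(1-q).
\end{aligned}
\end{equation}
Both are continuous in $(\beta,\rho)$ when $q>0$ and the second moment of $\rho$ stays bounded.

\begin{lemma}[{\bf Entropy inequality}]
\label{lem:stein}
$J^2\le2(1+\mathfrak a)\KL(\rho\mid\gamma_\rho)$.
\end{lemma}

\begin{proof}
Put $T=(Q-\beta\lambda r)/(\beta\sqrt q)$ and $f(z)=q^{-1/2}\tanh(\beta\lambda r+\beta\sqrt q\,z)$. Write $T,T'$ for $T(\zeta),T'(\zeta)$, and suppose first that $T$ is smooth with $T'>0$. A change of variables and Gaussian integration by parts give
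\begin{gather*}
\KL(\rho\mid\gamma_\rho)=K_1+K_2,\qquad K_1=\tfrac12\E(T-\zeta)^2,\qquad K_2=\E[T'-1-\log T'],\\
J=\E[Tf(T)-f'(T)]=\E[(T-\zeta)f(T)]+\E[f'(T)(T'-1)],\\
\mathfrak a=\max\big\{\E[f'(T)^2],\ \E[f'(T)^2T']\big\}.
\end{gather*}
We have $y-1-\log y\ge(y-1)^2/(2\max\{y,1\})$ and $f'\ge0$. Cauchy-Schwarz, applied separately on $\{T'>1\}$ and $\{T'<1\}$, gives $|\E[f'(T)(T'-1)]|\le\sqrt{2\mathfrak aK_2}$. Hence
\[
J^2\le\Big(\sqrt{2K_1\E f(T)^2}+\sqrt{2\mathfrak aK_2}\Big)^2\le2\big(\E f(T)^2+\mathfrak a\big)(K_1+K_2).
\]
For general $\rho$, keep $f$ fixed and run the Ornstein-Uhlenbeck semigroup on the law of $T$ for a time tending to $0$. This does not increase the relative entropy, and the other terms converge. Finally, $\E f(T)^2=1$.
\end{proof}

We also need a determinant bound that goes back to Plefka~\cite{P}. It is proved in Appendix~\ref{app}.

\begin{lemma}[{\bf Determinant}]
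\label{lem:det}
Let $c>0$. There is a $C$ such that, for each $\eta>0$, uniformly over diagonal $0\le D\le I$ with $\beta^2\tr D^2\le1-c$, the matrix $L=I+\beta^2(\tr D)D-\beta WD$ satisfies
\[
\tfrac1{2n}\log\det(L^\top L+\eta^2I)\le\tfrac12\beta^2(\tr D)^2+C\eta^2+o(1).
\]
\end{lemma}

\begin{lemma}[{\bf Stable TAP laws are Gaussian}]
\label{lem:gauss}
Almost surely, for all $\beta\in(0,\lambda]$, every TAP law $\rho$ at $\beta$ with $q(\rho)>0$ and $\mathfrak a(\beta,\rho)<1$ equals $\gamma_\rho$. In particular, $(r(\rho),q(\rho))$ solves \eqref{eq:fp}.
\end{lemma}

\begin{proof}
Let $C_0$ bound $\|h\|$ whenever $\|\Phi_\beta(h)\|\le1$ and $\|W\|_\op\le3$. We work with laws of second moment at most $C_0^2$. Fix a deterministic pair $(\beta,\rho)$ with $q>0$, $\mathfrak a<1$ and $\rho\ne\gamma_\rho$. By Lemma~\ref{lem:stein},
\[
\kappa=\min\big\{1,\ \KL(\rho\mid\gamma_\rho)-\tfrac14J^2\big\}>0 .
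\]
For a neighbourhood $U$ of $\rho$, let $\mathcal V(\epsilon)$ be the Lebesgue measure of
\[
\{h\in\R^n\colon\ \emp(h)\in U,\ \|h\|\le C_0,\ \|\Phi_\beta(h)\|\le\epsilon\}.
\]
We bound this volume from above, and then show that a single approximate solution would make it too large.

\step{1} Fix $h$ with $\emp(h)\in U$, and in this paragraph let $r,q,J$ be those of $\emp(h)$. Give $W$ an independent $N(0,2/n)$ diagonal. Outside an event of probability $e^{-c\epsilon^4n^2}$, this moves $\Phi_\beta(h)$ by at most $\epsilon^2$. The vector $\beta Wm$ is now centred Gaussian with covariance $\beta^2(qI+\frac1nmm^\top)$. Let $g=h-\beta\lambda rx$ and $w=g+\beta^2(1-q)m$, so that $\Phi_\beta(h)=w-\beta Wm+o(1)$. The density of $\beta Wm$ at $w$ is $2^{-1/2}(2\pi\beta^2q)^{-n/2}e^{-nI_0}$, with
\[
I_0=\frac1{2\beta^2q}\Big(\|w\|^2-\frac{\langle w,m\rangle^2}{2q}\Big)=\frac{\|g\|^2}{2\beta^2q}+\tfrac12\beta^2(1-q)^2-\tfrac14J^2 .
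\]
On a ball of radius $O(\epsilon\sqrt n)$ around $w$, this exponent changes by $O(\epsilon)$. A ball of radius $\epsilon\sqrt n$ has volume at most $(2\pi e\epsilon^2)^{n/2}$.

Replace $r,q,J$ by their values at $\rho$. The error in the exponent vanishes as $U$ shrinks. The integral over $h$ is then the probability that $n$ independent samples from $\gamma_\rho$ have empirical law in $U$. By Sanov's theorem and lower semicontinuity of $\KL$, for small $U$ and $\epsilon$ and large $n$,
\[
\E\,\mathcal V(\epsilon)\le(2\pi e\epsilon^2)^{n/2}\exp\big(-n[\tfrac12\beta^2(1-q)^2+\tfrac23\kappa]\big).
\]
Hence, for each such $\epsilon$, almost surely for large $n$,
\begin{equation}
\label{eq:volup}
\mathcal V(\epsilon)\le(2\pi e\epsilon^2)^{n/2}\exp\big(-n[\tfrac12\beta^2(1-q)^2+\tfrac12\kappa]\big).
\end{equation}

\step{2} Choose $\eta$ small compared to $\kappa$, then a much smaller neighbourhood $U'\subset U$ of $\rho$, and then $\epsilon$ small. Suppose that $\emp(h)\in U'$ and $\|\Phi_\beta(h)\|\le\epsilon^2$. Since $\mathfrak a<1$, Lemma~\ref{lem:det} applies to $D=\diag(\sech^2h)$. Let $A=(L^\top L+\eta^2I)^{1/2}$ and $y=\epsilon A^{-1}z$, with $z$ a standard Gaussian vector.

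The covariance of $y$ is at most $\epsilon^2\eta^{-2}I$. So, with probability at least $\frac12$, we have $|\|z\|-1|\le\eta$ and $\|y^2\|\le C\epsilon^2\eta^{-2}$, while $\langle x,Dy\rangle$ and $\langle m,Dy\rangle$ are $o(1)$. On this event $\emp(h+y)\in U$, and Taylor expansion gives
\[
\|\Phi_\beta(h+y)\|\le\epsilon^2+\|Ly\|+C\epsilon^2\eta^{-2}+o(1)\le\epsilon(1+2\eta),
\]
because $\|LA^{-1}\|_\op\le1$. On the same event the density of $y$ is at most $(2\pi\epsilon^2)^{-n/2}e^{-n(1-\eta)^2/2}\det A$. Lemma~\ref{lem:det} therefore yields
\[
\mathcal V(\epsilon(1+2\eta))\ge(2\pi e\epsilon^2)^{n/2}\exp\big(-n[\tfrac12\beta^2(1-q)^2+\tfrac14\kappa]\big).
\]
This contradicts \eqref{eq:volup} at $\epsilon(1+2\eta)$.

\step{3} We have $\|\Phi_{\beta'}(h)-\Phi_\beta(h)\|\le C|\beta'-\beta|$. Hence $(\beta,\rho)$ has a deterministic neighbourhood that almost surely contains no pair $(\beta',\rho')$ with $\rho'$ a TAP law at $\beta'$. By separability, countably many such neighbourhoods cover all the pairs to be excluded.
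\end{proof}

Put $\rho_\beta^\pm=N(\pm\beta\lambda r_\beta,\beta^2q_\beta)$, and let $\rho^0$ be the point mass at $0$. For these laws, the limit of $H/n$ in Lemma~\ref{lem:limit} equals $\cE(\beta)$ and $\beta/2$, respectively.

\begin{corollary}[{\bf TAP laws at high temperature}]
\label{cor:high}
For $0<\beta<1$, every TAP law is one of $\rho^0,\rho_\beta^+,\rho_\beta^-$. If $M$ is replaced by $W$, then the only TAP law is $\rho^0$.
\end{corollary}

\begin{proof}
Since $\tanh^3Q$ is non-decreasing, $\E[\zeta\Psi(Q(\zeta))]\le\E[\zeta\tanh Q(\zeta)]\le\sqrt q$. So $\mathfrak a\le\beta<1$, and Lemmas~\ref{lem:gauss} and~\ref{lem:well}(a) apply. The arguments of Sections~\ref{s:basic}, \ref{s:loc} and~\ref{ss:gauss} are unchanged when the spike in \eqref{eq:M} is removed. In that case they give $q=\E\tanh^2(\beta\sqrt q\,\zeta)\le\beta^2q$, so $q=0$.
\end{proof}

\subsection{The barrier}
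\label{ss:barrier}

Choose a convergence-determining sequence of functions $\psi_l$ that are bounded by $1$ together with their first three derivatives. Put
\begin{equation}
\dist(\pi,\pi')^2=\sum_{l\ge1}2^{-l}\big(\pi(\psi_l)-\pi'(\psi_l)\big)^2,\qquad
\Delta_\beta(\sigma)=\min_\pm\dist\big(\emp(\beta M\sigma),\Lambda_\beta(\rho_\beta^\pm)\big).
\end{equation}
By regularity of $\psi_l(h^1)$, we have $\sum_j(\partial_j\Delta_\beta)^2\le C/n$.

\begin{lemma}[{\bf Barrier around the wells}]
\label{lem:barrier}
Let $\beta_*\in(1/\lambda,\lambda)$. There are $\eta,c>0$ such that the following hold for all $\beta\in[\beta_*,\lambda]$.
\begin{itemize}
\item[(a)] If $\rho$ is a TAP law at $\beta$ and $\dist(\Lambda_\beta(\rho),\Lambda_\beta(\rho_\beta^\pm))\le4\eta$, then $\rho=\rho_\beta^\pm$.
\item[(b)] $\mu_\beta(\eta\le\Delta_\beta\le3\eta)\le e^{-cn}$ for large $n$, uniformly in $\beta$.
\end{itemize}
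\end{lemma}

\begin{proof}
We first identify $\rho$ from $\Lambda_\beta(\rho)$, and then use compactness twice.

\step{1} Suppose that $\Lambda_\beta(\rho)=\Lambda_\beta(\rho_\beta^+)$ for a probability measure $\rho$. Put $q=q(\rho)$ and $v=\beta^2|q-q_\beta|$. By \eqref{eq:kernel}, the semigroup is conjugate to Gaussian convolution, and so it acts injectively on probability measures.

If $q<q_\beta$, then $\rho_\beta^+=\rho p_v$. The density of $\rho_\beta^+$ divided by $\cosh$ is then a Gaussian convolution, and hence entire. But it has a pole at $\mathrm i\pi/2$.

If $q>q_\beta$, then $\rho=\rho_\beta^+p_v$. Start the diffusion $X$ from $\rho_\beta^+$. Then $\tanh X$ is a martingale with quadratic variation $\int\sech^4X$, so that by Lemma~\ref{lem:well}(b),
\[
q-q_\beta=\int_0^v\E\sech^4X_s\,ds\le\int_0^v\E\sech^2X_s\,ds\le v(1-q_\beta)<q-q_\beta .
\]
Both cases are impossible. Hence $q=q_\beta$ and $\rho=\rho_\beta^+$.

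\step{2} Suppose that (a) fails for every $\eta$, say with the sign $+$. Then there are $b_j\to\beta$ and TAP laws $\rho_j\ne\rho^+_{b_j}$ at $b_j$ with $\Lambda_{b_j}(\rho_j)\to\Lambda_\beta(\rho_\beta^+)$. The $\rho_j$ are tight, so Step 1 gives $\rho_j\to\rho_\beta^+$. By Gaussian integration by parts,
\[
\mathfrak a(\beta,\rho_\beta^+)=\beta^2\int\sech^4d\rho_\beta^+\le\beta^2(1-q_\beta)<1 .
\]
Thus $\mathfrak a(b_j,\rho_j)<1$ and $r(\rho_j)>0$ for large $j$. Lemmas~\ref{lem:gauss} and~\ref{lem:well}(a) give $\rho_j=\rho^+_{b_j}$, a contradiction.

\step{3} If (b) fails for every $c$, then along a subsequence $\beta$ converges and the probability in (b) is at least $e^{-\epsilon_nn}$, where $\epsilon_n\to0$ and $n\epsilon_n\to\infty$. Let $\chi\ge0$ be Lipschitz, equal to $1$ on $[\eta,3\eta]$ and to $0$ outside $(\eta/2,4\eta)$. Let $\nu$ be proportional to $e^{2n\epsilon_n\chi(\Delta_\beta)}\mu_\beta$. Then $\nu(\eta/2\le\Delta_\beta\le4\eta)\to1$.

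The conditional means of $\sigma_j$ under $\nu$ and $\mu_\beta$ differ by at most $2n\epsilon_n|\partial_j\chi(\Delta_\beta)|$. Hence $\Theta_\beta(\nu)\le C\epsilon_n\sqrt n$, so $\nu$ is a local equilibrium. This contradicts (a) and Lemma~\ref{lem:limit}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Escape from the saddle}
\label{s:esc}

The law $\rho^0$ is a TAP law at every temperature, so the preceding estimates cannot exclude it. Section~\ref{ss:boch} computes the second moment of a divergence. Section~\ref{ss:esc} shows that this moment would be negative if the dynamics stayed at $\rho^0$ when $\beta>1/\lambda$.

\subsection{Second moments}
\label{ss:boch}

For admissible $u$ define
\begin{equation}
\Gamma(u)=\sum_{i,j}\big[d_ju_j\,\partial_j\delta_i\,u_i(\sigma^j)+d_i\,\partial_ju_i\,\partial_i(d_ju_j)\big].
\end{equation}
A superscript $\circ$ means that $M$ is replaced by $W$. Put $\vartheta=|R|+n^{-1/2}$.

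\begin{lemma}[{\bf Bochner identity}]
\label{lem:boch}
Let $u$ be admissible, with $|u|^2+|\nabla u|_F^2\le\ell$ for all $\sigma$.
\begin{itemize}
\item[(a)] $|\E_\nu(\delta\cdot u)^2-\E_\nu\Gamma(u)|\le C\sqrt n\,\Theta_\beta(\nu)\,\ell$.
\item[(b)] $|\Gamma^\circ(u)|\le C\ell$ and $\Gamma(u)=\Gamma^\circ(u)-\frac{\beta\lambda}n\big(\sum_jx_jd^\circ_ju_j\big)^2+O(\vartheta\ell)$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Let $X=\delta\cdot u$, so that $|X|\le2\sqrt{n\ell}$. Formula \eqref{eq:ibp} with $w=Xu$ replaces $X^2$ by
\[
\sum_jd_ju_j\partial_jX=\sum_{i,j}d_ju_j\,\partial_j\delta_i\,u_i(\sigma^j)+\sum_i\delta_iw'_i,\qquad w_i'=\sum_jd_ju_j\partial_ju_i .
\]
Apply \eqref{eq:ibp} to $w'$, using $|w_i'|\le\ell$ and $\partial_i\partial_ju_i=0$. Both errors have the stated size.

(b) Insert $u_i(\sigma^j)=u_i-2\sigma_j\partial_ju_i$ and $\partial_i(d_ju_j)=d_j(\sigma^i)\partial_iu_j+u_j\partial_id_j$. This splits $\Gamma$ into four sums. By Cauchy-Schwarz, they are bounded by $C\ell$ times, respectively, $\|\nabla\delta\|_\op$, the largest column norm of $\nabla\delta$, the constant $1$, and the largest row norm of $\nabla d$. This proves the first claim.

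For $\psi=\tanh$ or $\psi=\sech^2$, Taylor's formula gives
\[
\partial_j\psi(h^1_i)=\beta M_{ij}\psi'(h^1_i)+M_{ij}^2\,\omega(h^1_i,M_{ij},\sigma_j),
\]
with $\omega$ bounded and Lipschitz. Removing the spike changes each $h^1_i$ by $O(\vartheta)$ and each $M_{ij}$ by $O(1/n)$. The change in the last term therefore has absolute row and column sums $O(\vartheta)$. It follows that
\[
\big\|\nabla\delta-\nabla\delta^\circ+\tfrac{\beta\lambda}n\diag(d^\circ)xx^\top\big\|_\op\le C\vartheta .
\]
In the same way, the rows and columns of $\nabla\delta-\nabla\delta^\circ$ and $\nabla d-\nabla d^\circ$ have norm $O(\vartheta)$, and $d_j-d_j^\circ=O(\vartheta)$. So the first sum changes by the stated square, and all other changes are $O(\vartheta\ell)$.
\end{proof}

\subsection{Instability of the saddle}
\label{ss:esc}

\begin{lemma}[{\bf The dynamics enters the wells}]
\label{lem:escape}
Let $t=t_n\in\cT$ and $\beta_t\to\beta\in(1/\lambda,1)$. Then $\Delta_{\beta_t}(\xi_t)\to0$ and $H(\xi_t)/n\to\cE(\beta)$ in probability.
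\end{lemma}

\begin{proof}
By Lemma~\ref{lem:limit} and Corollary~\ref{cor:high}, it suffices to exclude a subsequence along which the limit law equals $\rho^0$ with positive probability. Suppose that there is one.

\step{1} Let $\chi\colon\R\to[0,1]$ be smooth, equal to $1$ on $[-\frac13r_\beta,\frac13r_\beta]$ and to $0$ outside $[-\frac23r_\beta,\frac23r_\beta]$. Let $\nu$ be proportional to $\chi(R)\nu_t$. Its normalizing constant is bounded below, and $\E_\nu\vartheta\to0$. Writing $\chi(R)$ as its average over the two values of $\sigma_j$ plus $\sigma_j\partial_j\chi(R)$, we get
\[
\Theta_{\beta_t}(\nu)\le C\,\Theta_{\beta_t}(\nu_t)+C\,\E_{\nu_t}\Big(\sum_j(\partial_j\chi(R))^2\Big)^{1/2}=o(n^{-1/2}),
\]
because under $\nu_t$ the overlap concentrates on $\{0,\pm r_\beta\}$.

Since $\|\delta-\delta^\circ\|\le C\vartheta$, the measure $\nu$ is also a local equilibrium for the model without the spike. Take the matrices of Lemma~\ref{lem:rep} in that model and set $V=V_1^\circ+\dots+V_K^\circ$. Under $\nu$,
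\[
\bar V\delta\approx\bar V\delta^\circ\approx\sigma-m^{K,\circ},\qquad \langle\sigma,m^{K,\circ}\rangle\approx q_K^\circ .
\]
Along a subsequence we therefore have
\begin{equation}
\label{eq:b}
\E_\nu\|\bar V\delta\|^2\to b,\qquad \E_\nu\langle\sigma,\bar V\delta\rangle\to b,\qquad b=1-\lim\E_\nu q_K^\circ .
\end{equation}
By Lemma~\ref{lem:limit} and the last statement of Corollary~\ref{cor:high}, $b\to1$ as $K\to\infty$. Fix $K$ such that $\beta\lambda b>1$.

\step{2} For $z\in\R^n$ let $u(z)=\bar V^\top z$. Define symmetric matrices $A,A'$ by
\[
z^\top Az=\Gamma^\circ(u(z)),\qquad z^\top A'z=\sum_jz_jd_j^\circ u_j(z).
\]
They are functions of $(\sigma,W,\beta_t)$ and do not involve $x$. Their operator norms are bounded whenever $\|W\|_\op\le3$, by Lemmas~\ref{lem:div}(a) and~\ref{lem:boch}(b).

Apply Lemma~\ref{lem:boch} to $u(z)$ for each of the $n$ coordinate vectors $z$, and average. The squares in part (b) contribute $O(n^{-2}|\bar V(xd^\circ)|^2)=O(1/n)$. By \eqref{eq:b}, $\E_\nu\tr A\to b$. Next apply \eqref{eq:ibp} to $w=\bar V^\top\sigma$, for which $\partial_jw_j=\bar V_{jj}$. By \eqref{eq:b} again, $\E_\nu\tr A'\to b$.

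\step{3} We claim that, in $\nu$-probability,
\begin{equation}
\label{eq:hw}
\tfrac1nx^\top Ax-\tr A\to0,\qquad \tfrac1nx^\top A'x-\tr A'\to0 .
\end{equation}
Let $S$ be the set of $\sigma$ for which one of these differences exceeds a rational $\epsilon>0$ in absolute value. For fixed $\sigma$ and $W$ with $\|W\|_\op\le3$, the Hanson-Wright inequality \cite{RV} bounds the probability over $x$ that $\sigma\in S$ by $4e^{-3cn}$, with $c=c(K,\epsilon)>0$. Also $\E e^{\beta_t\sigma^\top W\sigma/2}\le e^{n\beta_t^2/4}$. Use Markov's inequality and a union bound over the $N=e^{o(n)}$ times. Almost surely, for large $n$ and all $t$, we get
\[
Z_{\beta_t}\big(S\cap\{\lambda^2R^2\le2c\}\big)\le e^{n(\beta_t^2/4-c)} .
\]

On the other hand, combine Lemma~\ref{lem:limit}, Corollary~\ref{cor:high} and the bound $\cE(\beta)\ge\beta/2$. They show that $\E[\beta_s/2-H(\xi_s)/n]_+\to0$, uniformly over $s\in\cT$ with $s\le t$ and $\beta_s$ bounded away from $0$. Since $|H|\le Cn$, it follows that $\cW_t\ge n(\beta_t^2/4-c/2)$ with probability tending to $1$. Lemma~\ref{lem:work}(a) now gives $\nu_t(S\cap\{\lambda^2R^2\le2c\})\to0$, which proves \eqref{eq:hw}.

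\step{4} Apply Lemma~\ref{lem:boch} to $u(x)$, with $\ell=Cn$. By \eqref{eq:hw} and Jensen's inequality,
\[
0\le\tfrac1n\E_\nu(\delta\cdot u(x))^2=\E_\nu\big[\tr A-\beta\lambda(\tr A')^2\big]+o(1)\le b-\beta\lambda b^2+o(1).
\]
This contradicts $\beta\lambda b>1$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Proof of the main theorem}
\label{s:proof}

As long as the dynamics stays in the wells, its work matches the equilibrium free energy up to $o(n)$. By Lemma~\ref{lem:work}(a), it then cannot reach the barrier.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $\beta_*\in(1/\lambda,1)$ and take $\eta,c$ from Lemma~\ref{lem:barrier}. Choose $t_*\in\cT$ with $\beta_{t_*}\ge\beta_*$ and $\beta_{t_*}\to\beta_*$. Let $\tau$ be the first $t\ge t_*$ with $\Delta_{\beta_t}(\xi_t)\ge\eta$, or $N+1$ if there is none. By Lemma~\ref{lem:escape}, $\PP[\tau>t_*]\to1$.

\step{1} Let $t\in\cT$ and $\beta_t\to\beta>0$. We claim that
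\[
\E\Big[\big|H(\xi_t)/n-\cE(\beta_t)\big|\,1_{\{t<\tau\}}\Big]\to0 .
\]
For $\beta\le1/\lambda$ this follows from Lemma~\ref{lem:limit} and Corollary~\ref{cor:high}. For $1/\lambda<\beta\le\beta_*$ it follows from Lemma~\ref{lem:escape}. For $\beta>\beta_*$ it follows from Lemmas~\ref{lem:limit} and~\ref{lem:barrier}(a), because $\Delta_{\beta_t}(\xi_t)<\eta$ when $t_*\le t<\tau$. By compactness, the convergence is uniform over $t\in\cT$ with $\beta_t$ bounded away from $0$. Summing over $t$, and using $|H|\le Cn$ and Lemma~\ref{lem:well}(c), we obtain
\begin{equation}
\label{eq:track}
\max_{t\le\tau\wedge N}\big|\tfrac1n\cW_t-F(\beta_t)\big|\to0\qquad\text{in probability}.
\end{equation}

\step{2} One step changes $\Delta_{\beta_t}(\xi_t)$ by $o(1)$. So, if $t_*<\tau\le N$, then $\Delta_{\beta_\tau}(\xi_\tau)\in[\eta,3\eta]$. By \eqref{eq:track} and Lemma~\ref{lem:upper}, outside an event of vanishing probability we then also have $\cW_\tau\ge\log Z_{\beta_\tau}-cn/2$. Lemmas~\ref{lem:work}(a) and~\ref{lem:barrier}(b) give
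\[
\PP[\tau\le N]\le o(1)+\sum_{t_*<t\le N}e^{cn/2}\mu_{\beta_t}(\eta\le\Delta_{\beta_t}\le3\eta)\le o(1)+Ne^{-cn/2}\to0 .
\]
Hence \eqref{eq:track} holds with the maximum over all $t\le N$, and also in $L^1$. Lemmas~\ref{lem:work}(b) and~\ref{lem:upper} now prove part (b). They also show that $\frac1n\log Z_\lambda\to F(\lambda)$.

\step{3} For $\epsilon>0$ let $S_\beta=\{\sigma\colon||R(\sigma)|-r_\beta|\ge\epsilon\}$. There is a $c'>0$ such that, for large $n$,
\begin{equation}
\label{eq:gap}
Z_\beta(S_\beta)\le e^{n(F(\beta)-c')},\qquad 0\le\beta\le\lambda .
\end{equation}
For small $\beta$ this follows from Hoeffding's inequality and $|H|\le Cn$. For the remaining $\beta$ it follows from Lemmas~\ref{lem:upper} and~\ref{lem:well}(b,c), by compactness. Apply Lemma~\ref{lem:work}(a) with $w=n(F(\beta_t)-c'/2)$ and sum over $t$. This proves part (a).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
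The laws of $\log Z_\lambda$ and $\log Z_\lambda(S_\lambda)$ given $x$ do not depend on $x$. By Gaussian concentration, a deviation of order $n$ from their means is exponentially unlikely. With \eqref{eq:gap} and $\frac1n\log Z_\lambda\to F(\lambda)$, this gives $\E\mu_\lambda(S_\lambda)\le e^{-cn}$.

Given $M$, the vector $x$ is itself a sample from $\mu_\lambda$. Hence the set $S'=\{(\sigma,\sigma')\colon||\langle\sigma,\sigma'\rangle|-r_\lambda|\ge\epsilon\}$ also satisfies $\E\mu_\lambda^{\otimes2}(S')\le e^{-cn}$. By the entropy inequality and Theorem~\ref{thm:main}(b), almost surely
\[
\nu_N^{\otimes2}(S')\le\frac{2\KL(\nu_N\mid\mu_\lambda)+\log2}{-\log\mu_\lambda^{\otimes2}(S')}\to0 .
\]
Thus $\langle\xi^l,\xi^{l'}\rangle^2\to r_\lambda^2$ for $l\ne l'$, and $R(\xi^l)^2\to r_\lambda^2$ by Theorem~\ref{thm:main}(a). The error of $\hat X$ therefore tends to $1-2r_\lambda^2+\frac1k+(1-\frac1k)r_\lambda^2$. The optimal estimator is the posterior mean of $xx^\top$. Its error is $1-\E\int\langle\sigma,\sigma'\rangle^2d\mu_\lambda^{\otimes2}$, which tends to $1-r_\lambda^2$.
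\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\appendix

\section{The determinant of the linearized equations}
\label{app}

We prove Lemma~\ref{lem:det}. Let $s$ be a semicircular element that is free from the algebra of diagonal matrices, and let $\tau$ be the trace on the von Neumann algebra that they generate. By Lemma~\ref{lem:unif}, the normalized trace of a word in $W$ and $D$ differs by $o(1)$ from $\tau$ of the same word in $s$ and $D$, uniformly in $D$. Put
\[
L_b=1+b^2(\tr D)D-b\,sD,\qquad 0\le b\le\beta .
\]
Approximate $\log(\cdot+\eta^2)$ by polynomials. It then suffices to show that $\|L_\beta^{-1}\|_\op\le C$ and $\frac12\tau(\log L_\beta^*L_\beta)=\frac12\beta^2(\tr D)^2$.

\step{1} In the Fock space model, $s=a+a^*$ with $a^*D'a=\tr D'$ for every diagonal $D'$. As in Bo\.zejko~\cite{Bo}, we use the normally ordered products
\[
Q_k=\sum_{j=0}^k(aD)^j(a^*D)^{k-j}.
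\]
They satisfy $Q_0=1$, $Q_1=sD$ and $Q_{k+1}=sDQ_k-(\tr D)DQ_{k-1}$. Both $(aD)^j$ and $(a^*D)^j$ have norm at most $(\tr D^2)^{(j-1)/2}$ for $j\ge1$. Hence
\[
b^k\|Q_k\|_\op\le\beta^2(k+1)(1-c)^{(k-2)/2},\qquad k\ge2 .
\]
So $\sum_kb^kQ_k$ converges in norm, and by the recursion it is a right inverse of $L_b$. The algebra is finite, so this is the inverse, and $\|L_b^{-1}\|_\op\le C$.

\step{2} As in Lemma~\ref{lem:orth}, we have $\tau(Q_kD)=0$ for $k\ge1$ and $\tau(Q_ksD)=0$ for $k\ne1$, while $\tau(Q_1sD)=(\tr D)^2$. Therefore
\[
\frac{d}{db}\,\tfrac12\tau(\log L_b^*L_b)=\mathrm{Re}\,\tau\big(L_b^{-1}[2b(\tr D)D-sD]\big)=b(\tr D)^2 .
\]
Integration over $b\in[0,\beta]$ completes the proof. \qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\end{document}
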